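\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\cp}{\mathbb{C}\mathrm{P}^1}
\newcommand{\intr}{\operatorname{int}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{jthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Flat conformal structures on circle bundles]{Flat conformal structures on circle bundles\\ and other $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every oriented circle bundle over a closed oriented surface of genus at least two admits a flat conformal structure, whatever its Euler number. Together with an obstruction of Goldman, this settles the question of which circle bundles are conformally flat. We also show that $M\#(S^1\times S^2)$ is conformally flat for every closed oriented $3$-manifold $M$. The structures are built from a prescribed monodromy by grafting lunes, an operation used by Gupta for $\cp$-structures, with the help of flexibility theorems of Eliashberg and Eliashberg--Mishachev.
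\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented $3$-manifold, and let $G=\mathrm{SO}_0(4,1)$ be the group of orientation-preserving M\"obius transformations of $S^3$. A \textit{flat conformal structure} on $M$ is an atlas of charts to $S^3$ with transition maps in $G$. It determines a monodromy representation $\rho:\pi_1(M)\to G$. We call $M$ \textit{conformally flat} if it has such a structure, or equivalently, a locally conformally flat Riemannian metric.

Let $M(g,e)$ be the oriented circle bundle of Euler number $e$ over the closed oriented surface of genus $g$. We determine which of these manifolds are conformally flat.

\begin{thm}\label{thm1}
The circle bundle $M(g,e)$ is conformally flat if and only if $g\neq 1$ or $e=0$.
\end{thm}

The new content is the existence for all $g\geq 2$ and all $e$. We prove more generally that $M$ is conformally flat whenever $\pi_1(M)$ surjects onto a free group of rank two. This includes every oriented Seifert manifold over an oriented base of genus at least two.

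The problem goes back to Goldman \cite{Go1}, who showed that the non-trivial bundles over the torus are not conformally flat. The first examples with $g\geq2$ and $e\neq 0$ are due to Gromov--Lawson--Thurston \cite{GLT}, Kuiper \cite{Ku} and Kapovich \cite{Ka1}. Luo \cite{Luo} proved existence for $|e|\leq g-1$, and Anan'in--Chiovetto \cite{AC} found examples with $|e|=\frac35(2g-2)$, the largest ratio we know of. These constructions come from complete hyperbolic structures on plane bundles, for which Gromov--Lawson--Thurston conjectured the inequality $|e|\leq 2g-2$. By Theorem \ref{thm1}, no bound on $e$ holds for general flat conformal structures. Our structures have non-discrete monodromy, so they do not decide the conjecture for hyperbolic plane bundles.

Kapovich also showed that every $M$ becomes conformally flat after a connected sum with some manifold depending on $M$ (see \cite{Ka1,Ka2}). We show that a single handle always suffices.

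\begin{thm}\label{thm2}
For every closed connected oriented $3$-manifold $M$, the manifold $M\#(S^1\times S^2)$ is conformally flat.
\end{thm}

Our approach is to prescribe the monodromy first. For surfaces, this is possible by the following result of Gallo--Kapovich--Marden.

\begin{jthm}[\cite{GKM}]
A representation into $\mathrm{PSL}_2(\C)$ of the fundamental group of a closed oriented surface of genus at least two is the monodromy of a $\cp$-structure exactly when it is non-elementary and lifts to $\mathrm{SL}_2(\C)$.
\end{jthm}

\textit{About the proof.} We deduce Theorems \ref{thm1} and \ref{thm2} from a three-dimensional counterpart.

\begin{thm}\label{thm3}
A representation $\rho:\pi_1(M)\to G$ with dense image is the monodromy of a flat conformal structure on $M$ if and only if it lifts to the double cover $\mathrm{Spin}(4,1)$.
\end{thm}

One step of the proof parallels Gupta's extension of \cite{GKM} to punctured surfaces \cite{Gu}, which builds on work of Thurston. He starts from a pleated plane, which has the right monodromy but is bent, and obtains a developing map by grafting lunes along the bending locus. Any number of further full turns can then be inserted without changing the monodromy (see also \cite{Go2}).

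We also graft lunes, with wrinkled maps in place of pleated planes. Grafting a lune at each wrinkle produces a branched map, and reflections turn this into a flat conformal structure on a product $\Sigma\times S^1$. Taking $k$ full turns around the circle gives a handlebody $\Sigma\times[0,k]$, whose topology and monodromy do not depend on $k$. We arrange that each turn carries a collection of ``bumps'' that can be used to fill one hole in a partially defined structure. The density of $\rho$ lets us place this handlebody in $M$ and lead its boundary past every hole. The essential point is that the holes lie in a precompact family that is known \textit{before} the handlebody is built.

Several other ingredients have known sources. Reducing to finitely many holes, each filled with the help of a standard object, is the scheme of Borman--Eliashberg--Murphy \cite{BEM}. Controlling the branch locus by a local move on three-fold covers is in the spirit of Hilden--Montesinos--Thickstun \cite{HMT}. Necklaces of balls appear in \cite{GLT,Ku}, and the reflection trick in \cite{Ka2}. Lemma \ref{domain} resembles the construction of monotone maps in \cite{Wa}.

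\section{Preliminaries}

\subsection{Flat conformal structures}\label{fcs}

A representation $\rho:\pi_1(X)\to G$ defines a flat $S^3$-bundle over the oriented $3$-manifold $X$, whose sections are the $\rho$-equivariant maps $\widetilde X\to S^3$. Immersions between $3$-manifolds preserve orientation unless we say otherwise. A section is \textit{immersive} if it is an immersion in flat trivializations. Such a section is the developing map of a flat conformal structure with monodromy $\rho$.

A local homeomorphism serves equally well, since a $3$-manifold has a unique smooth structure up to diffeomorphism. In particular, we may glue immersive sections on the two sides of a surface as soon as they agree on the surface.

Suppose $\rho$ has been lifted to $\mathrm{Spin}(4,1)$. Then the vertical tangent bundle has a spin structure, and an immersive section over $U\subset X$ pulls it back to $U$. Given a spin structure $\sigma$ on $X$, we call the section \textit{admissible} if it comes with an isomorphism between this pull-back and $\sigma|_U$. In a chart, the $1$-jet of the section is a map to $S^3\times \mathrm{GL}_3^+(\R)$, and the isomorphism is a lift of this map to the universal cover. Note that this cover is $2$-connected.

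\subsection{Grafting}

A map $f:X\to S^3$ is \textit{simply branched} along a link $L$ if it is an orientation-preserving local homeomorphism off $L$, and has the form $(z,t)\mapsto(z^2,t)$ near each point of $L$. Here $(z,t)\in\C\times\R$, the chart in the source is topological, and the chart in the target is smooth. Thus $f(L)$ is a union of smooth immersed curves.

A \textit{lune} is a ball in $S^3$ bounded by two smooth discs with a common boundary. A \textit{full lune} is $S^3$ slit along a smooth disc. Suppose $f$ embeds a disc $\Delta\subset X\setminus L$ onto a smooth disc. To \textit{graft along} $\Delta$, cut $X$ along $\Delta$ and insert the full lune slit along $f(\Delta)$, matching opposite sides. This inserts a ball, so $X$ is unchanged, and the new map is simply branched along $L\cup\partial\Delta$.

\begin{lem}[Merging]\label{merge}
Let $f$ be simply branched along $L$. Let $U\subset X$ be a connected open set meeting $L$ in two components $B$ and $K$, where $K$ bounds a tame disc in $U\setminus B$. Then $f$ can be changed in a compact subset of $U$ so that $B\cup K$ is replaced by one knot, isotopic to $B$ in $U$.
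\end{lem}

\begin{proof}
Choose a ribbon in $U$ from $B$ to $K$ that otherwise misses $B$ and the disc. We take it to be of the form $\{z\geq0,\ |t|\leq\epsilon\}$ in the local models at its ends. If its core is generic and it is thin, $f$ embeds it. Shorten it very slightly at both ends, round the corners, and graft along the resulting disc $\Delta$.

Near each end we now have a connected three-fold cover of a cylinder $\Omega\times[0,1]$, simply branched over two vertical segments. Two of its sheets are old, and the third lies in the lune. Such a cover is unique, so we may take $\Omega=\{|u|\leq10\}$ and the cover to be $(y,t)\mapsto(y^3-3y,t)$. Replace it by
\[
(y,t)\mapsto (y^3-3e^{i\theta(t)}y,\ t),
\]
where $\theta$ increases from $0$ to $2\pi$ and is constant near $t=0,1$. The two covers are isomorphic over the boundary of the cylinder, because the coefficient $e^{i\theta}$ can be shrunk to $0$ without any critical value meeting $\partial\Omega$. The new cover is again a cylinder, and its critical points $\pm e^{i\theta(t)/2}$ make one half twist.

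The effect on the link is a surgery along a half-twisted band. Doing this at both ends replaces $B\cup\partial\Delta\cup K$ by a band sum. Since $\partial \Delta$ and $K$ bound disjoint discs that miss $B$ and the interiors of the bands, this sum is isotopic to $B$.
\end{proof}

\subsection{Flexibility theorems}

We use three known results. The first is the relative immersion theorem of Hirsch, in the form due to Gromov.

\begin{thm}[see \cite{Gr,EM2}]\label{hirsch}
Let $X$ be an oriented $3$-manifold without boundary, and $C\subset X$ a closed subpolyhedron such that no component of $X\setminus C$ has compact closure. Let $\Phi:TX\to TS^3$ be a fiberwise orientation-preserving isomorphism that is the differential of a map near $C$. Then $\Phi$ is homotopic, through such isomorphisms and relative to $C$, to the differential of an immersion.
\end{thm}

We need the next two only on balls, where their formal hypotheses hold automatically because $\pi_2(S^3\times\mathrm{GL}_3^+(\R))=0$.

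\begin{thm}[Wrinkling theorem, \cite{EM1}]\label{wrinkle}
An immersion to $S^3$ defined near the boundary of a $3$-ball extends to a map of the ball that is an immersion outside finitely many disjoint closed balls. Near each of these, in charts of the source and target, the extension is the germ along the unit ball of
\[
(y,t)\mapsto\big(y,\ t^3+3(|y|^2-1)t\big),\qquad (y,t)\in\R^2\times\R .
\]
\end{thm}

A map \textit{folds} along a surface $H$ if it has the local form $(y,t)\mapsto(y,t^2)$, with $H=\{t=0\}$.

\begin{thm}[Relative folding theorem, \cite{El}; see also {\cite[\S2.1.3]{Gr}}]\label{fold}
Let $X$ be an open $3$-ball divided in two by a plane $H$, and let $X'\subset X$ be a closed ball whose interior meets $H$. Let $f$ be a map to $S^3$, defined near $X\setminus\intr X'$, that folds along $H$. Suppose that it is an immersion on one side of $H$ and an orientation-reversing immersion on the other. Then $f|_{X\setminus\intr X'}$ extends to a map on $X$ with the same properties.
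\end{thm}

\subsection{Uniform immersions}

A family of immersions from domains in $\R^3$ to $S^3$ is \textit{uniform} if their $C^2$-norms and the inverses of their derivatives are bounded. We use two elementary facts about a uniform family on a fixed compact domain.
\begin{itemize}
\item[(U1)] For every $\epsilon>0$ it has a finite $\epsilon$-net for the $C^1$-distance.
\item[(U2)] Given a cut-off function $\chi$, there is $\epsilon>0$ such that, if two members $u,u'$ are $\epsilon$-close, then $u+\chi(u'-u)$ is again a uniform immersion.
\end{itemize}
Such sums are formed in $\R^4$ and projected radially to $S^3$. Let $\BB_r\subset\R^3$ be the closed ball of radius $r$ about $0$.

\begin{lem}\label{local}
Let $Z\subset\BB_3$ be compact, let $0<\delta<1$, and let $F$ be an admissible uniform immersion on the $\delta$-neighborhood of $Z$. Then there is an admissible uniform immersion $F'$ on the $(\delta/10)$-neighborhood of $(Z\cup\BB_1)\setminus\BB_\delta$ that agrees with $F$ outside $\BB_2$. Its bounds depend only on $\delta$ and the bounds for $F$.
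\end{lem}

\begin{proof}
Choose unions $Z_1\subset Z_2$ of cubes of a fixed fine grid, such that $Z_1$ contains the $(\delta/10)$-neighborhood of $Z$, while $Z_2$ contains that of $Z_1$ and lies within $\delta/2$ of $Z$. There are finitely many possibilities, so we fix one. Put $C=Z_2\setminus\intr\BB_{3/2}$, and choose $\chi$ supported in $C$ and equal to $1$ on $Z_1\setminus\BB_2$.

Take a finite net $F_1,\ldots,F_n$ as in (U1) and (U2). The $1$-jet of each $F_i$ has finitely many lifts on $C$, and each lift extends over $\R^3$ by $2$-connectedness. Remove from $\R^3$ the origin, and one point from each component of $\R^3\setminus C$ not containing the origin. The latter points lie outside $Z_2\cup\intr\BB_{3/2}$. For each $i$ and each lift, Theorem \ref{hirsch} extends $F_i|_C$ to an admissible immersion $F_i'$ of this punctured space.

If $F$ is close to $F_i$, use the lift determined by that of $F$, and set $F'=F_i'+\chi(F-F_i)$. Only finitely many maps $F'_i$ occur, which gives the bounds.
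\end{proof}

Regard $G$ as acting on $\HH^4$, and let $o\in\HH^4$ be the point fixed by $\mathrm{SO}(4)$. Let $W$ be a compact connected spin $3$-manifold with boundary, carrying a flat bundle with lifted monodromy $\rho$.

\begin{defn}\label{bounded}
\textit{Bounded data} on $W$ consist of a continuous Riemannian metric, a function $s$ and a section $F$ with the following properties.
\begin{itemize}
\item[(B1)] There is an atlas of uniformly bi-Lipschitz charts onto balls and half-balls, with uniformly $C^2$-bounded transitions. Every ball of some uniform radius lies in a chart.
\item[(B2)] The function $s:\widetilde W\to\HH^4$ is $\rho$-equivariant and maps unit balls to sets of uniformly bounded diameter. It need not be continuous.
\item[(B3)] $F$ is an admissible uniform section over a collar of $\partial W$ of uniform width.
\end{itemize}
Here a section is \textit{uniform} if, near each $y\in\widetilde W$, it becomes a uniform immersion after composition with an element of $G$ taking $s(y)$ to $o$.
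\end{defn}

What matters is the size of the constants. In the next two lemmas, the constants in the conclusion depend only on those in the hypotheses. A \textit{uniform embedding} is one that is uniformly bi-Lipschitz at unit scale and $C^2$-bounded in the charts.

\smallskip
\textit{Remark.} If $r:W\to(0,1]$ is uniformly Lipschitz, then dividing lengths by $r$ preserves (B1). Indeed, it suffices to magnify the chart around each point $y$ by $1/r(y)$.

\begin{lem}\label{arcs}
Assume (B1). Consider finitely many paths, uniformly far from $\partial W$, with uniformly separated initial points and uniformly bounded total length in each unit ball. Given $\epsilon>0$, they can be moved by at most $\epsilon$, fixing the initial points, to arcs with disjoint uniformly embedded tubular neighborhoods.
\end{lem}

\begin{proof}
Approximate the paths by polygons, straight in charts, whose sides have a small uniform length. Choose the vertices one at a time, each from a ball of uniform radius. Fix $d_2\ll d_1\ll1$. We ask that a new vertex be $d_1$-far from the earlier sides and the initial points. We also ask that the new side be $d_2$-far from those of them not adjacent to it, and make an angle at least $d_1$ with the preceding side.

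Only boundedly many sides and points are nearby. Since the dimension is three, the excluded vertices form a set of volume $O(d_1+d_2/d_1)$. So a choice is possible for uniform $d_1$ and $d_2$. Finally, round the corners.
\end{proof}

\begin{lem}\label{global}
Let $W$ carry bounded data. Let $P$ be a fixed ball and $P'\subset\intr P$ a smaller one. Suppose that $P_j\subset W$ are disjoint uniformly embedded copies of $P$, and that every point of $W$ is at uniformly bounded distance from one of them. Then there is a uniform immersive section over $W\setminus\bigcup_j\intr P_j'$ that equals $F$ on a collar of uniform width.
\end{lem}

\begin{proof}
Choose charts onto $\BB_4$ of a small uniform size, uniformly far from $\partial W$ and with uniformly separated centers. We require their balls $\BB_1$, together with the half of the collar adjacent to $\partial W$, to cover $W$.

By Lemma \ref{arcs}, we can join the centers to points well inside the $P'_j$ by uniformly disjoint arcs of bounded length. Pushing along these arcs gives a diffeomorphism of $W$ that is uniformly $C^2$-bounded, together with its inverse. It is the identity on a uniform collar, and is isotopic to the identity along tracks of bounded length. It therefore takes uniform sections to uniform sections. For a uniform $\delta$, it takes each ball $\BB_\delta$ into some $P_j'$. So it is enough to find a uniform section off the balls $\BB_\delta$.

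Divide the charts into a bounded number of classes, each consisting of disjoint charts. Over each chart use a flat trivialization in which $s$ takes the value $o$ at the center. By (B2), the transitions lie in a uniform compact subset of $G$. Starting from $F$ on the half collar, apply Lemma \ref{local} in all the charts of the first class, then in those of the second, and so on. The bounds deteriorate only a bounded number of times.
\end{proof}

\subsection{The model solid torus}\label{model}

Write $S^3\subset\C^2$ and fix the map
\[
f_0:S^3\to S^3,\qquad f_0(z,w)=\frac{(z^2,w)}{|(z^2,w)|},
\]
which is simply branched along the unknot $B=\{z=0\}$. Let $R=\{|w|\leq|z|\}$, a solid torus with coordinates $(w,\arg z)$, and let $\mathcal C=\{|z|/2\leq|w|\leq|z|\}$ be a collar of $\partial R$.

Fix a closed form $\eta=\beta(\arg w)\,d\arg w$ on $\mathcal C$, where $\beta$ has small support and integral $1$. Fix a smooth ball $P\subset\mathcal C$ that meets $\partial R$ in a disc $D$, and misses both $\operatorname{supp}\eta$ and $\{\arg z=0\}$.

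For $a$ in the Lie algebra of $G$, the connection $d+a\eta$ on $\mathcal C\times S^3$ is flat. Fix $a_0>0$ such that $f_0$ is an immersive section for this connection whenever $|a|\leq a_0$. We write $\mathcal C_a$ for $\mathcal C$ with the resulting flat conformal structure.

\begin{defn}
A \textit{system of bumps} is a union $O$ of finitely many disjoint balls, together with an immersion $f:R\cup O\to S^3$ equal to $f_0$ near $R$. The balls lie just outside $R$ and are attached along discs in $\intr D$, so that $R\cup O$ is a smooth solid torus. The rest of the boundary of each ball is its \textit{free face}.
\end{defn}

\section{Proofs of Theorems \ref{thm1} -- \ref{thm3}}

\subsection{Step 1: filling holes with bumps}

Let $A$ be a collar of $\partial P$ in $P$.

\begin{prop}\label{prop1}
Let $\mathcal K$ be a uniform family of immersions $A\to S^3$, all equal to $f_0$ on a fixed neighborhood of $D$. Then there is a system of bumps $(O,f)$ with the following property. For every $u\in\mathcal K$, there is an orientation-preserving locally injective map $P\cup O\to S^3$ that equals $u$ on $\partial P\setminus D$, and equals $f$ on the rest of $\partial(P\cup O)$.
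\end{prop}

\begin{proof}
After making $A$ thinner, the members of $\mathcal K$ equal $f_0$ on the part $U$ of $A$ lying over a disc slightly larger than $D$. Let $\chi$ equal $1$ on $\partial P$ and vanish near the inner boundary of $A$. Choose a net $u_1,\ldots,u_n$ in $\mathcal K$ as in (U1) and (U2). Choose disjoint balls $O_1,\ldots,O_n$ as in the definition, attached along discs $D_i$ and with free faces $H_i$.

Glue $P\cup O_i$ along $H_i$ to a second, oppositely oriented, copy of $O_i$. The interior of the result is an open ball divided by $H_i$. We prescribe a map on a collar of its boundary. On $P$ we use $u_i$, taking the collar thick enough to contain $A\setminus U$. On both copies of $O_i$ we use $f_0$. The prescriptions on the two sides of $H_i$ coincide, so the map folds there once the distance to $H_i$ is reparametrized as $t^2$.

Apply Theorem \ref{fold}, restrict to the two sides, and undo the reparametrization. We obtain immersions $w_i:P\cup O_i\to S^3$ and $v_i:O_i\to S^3$ such that
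\[
w_i=v_i \text{ on } H_i,\qquad v_i=f_0\text{ near }D_i,\qquad w_i=u_i\text{ on }(A\setminus U)\cup(\partial P\setminus D_i).
\]
Put $O=\bigcup O_i$, and $f=v_i$ on $O_i$.

Let $u\in\mathcal K$ be close to $u_i$. The difference $u-u_i$ is supported where $w_i=u_i$, so $w_i+\chi(u-u_i)$ is an immersion of $P\cup O_i$. It equals $f_0$ on $D_j$ for $j\neq i$, and we extend it over $O_j$ by $v_j$. This map has the required boundary values.
\end{proof}

\subsection{Step 2: obtaining a product structure by grafting}

\begin{prop}\label{prop2}
Let $(O,f)$ be a system of bumps. There are a compact oriented surface $\Sigma$ with one boundary component, and a non-empty open set $\mathcal U\subset\mathrm{Hom}(\pi_1(\Sigma),G)$, with the following property. Each element of $\mathcal U$, extended trivially over the circle, is the monodromy of a flat conformal structure on
\[
(\Sigma\times S^1)\cup_{\partial R}\mathcal C .
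\]
This structure is $\mathcal C_a$ on $\mathcal C$, for some $|a|\leq a_0$. It contains $O$, attached along $D$ and developed by $f$. The surface $\Sigma\times\{1\}$ misses $O$ and meets $\partial R$ in $\{\arg z=0\}$.
\end{prop}

\begin{proof}
\textit{Grafting.} Choose a ball in $S^3\setminus(B\cup\intr(R\cup O))$ that meets $\partial(R\cup O)$ in a disc containing the free faces in its interior. Extend $f$ by $f_0$ outside this ball, and by Theorem \ref{wrinkle} inside it.

In the model of a wrinkle, the unit ball maps homeomorphically, reversing orientation, onto the lens
\[
\{(y,u):|y|\leq1,\ |u|\leq2(1-|y|^2)^{3/2}\}.
\]
Remove the unit ball, and graft in its place the complementary lune of this lens in $S^3$, using $f$ to identify the boundaries. The manifold is still $S^3$. Along the two faces, the exterior of the unit ball maps into the lens and the lune lies outside it, so the new map is a local homeomorphism there. Near the rim $\{|y|=1,\ t=0\}$, the exterior covers the lens twice and its complement once, and the lune covers the complement once more. So the new map is simply branched along the rim.

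The rims bound disjoint discs missing $B\cup R\cup O$, and we merge them into $B$ one at a time by Lemma \ref{merge}. This extends $f$ to a map $S^3\to S^3$ that is simply branched along one knot $B'$, isotopic to $B$ in the complement of $R\cup O$.

\smallskip
\textit{Reflecting.} Choose $\infty$ off $f(B')$, so that $f(B')$ is a smooth immersed curve in $\R^3$. Let $\mathcal N$ be a thin normal disc bundle of this curve, with the pulled-back Euclidean metric. A neighborhood of $B'$ is a double cover of $\mathcal N$ branched along the core.

For a large even $\nu$, the intermediate value theorem gives $\nu$ successive points around the core with all consecutive chords of the same length $\ell$. Consider the balls of radius $\ell/\sqrt2$ in $\mathcal N$ about these points. Consecutive ones meet orthogonally. The core is almost straight at scale $\ell$, so the other pairs are disjoint and the union is a regular neighborhood of the core.

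Remove the interior of the preimage of this union from the neighborhood of $B'$, and call the remaining manifold $X$. It is immersed by $f$. Its boundary consists of $\nu$ annuli, which map into round spheres and meet at right angles along meridians of $B'$. As $B'$ is isotopic to $B$, we have $X=\Pi\times S^1$, where $\Pi$ is a $\nu$-gon and the product structure on $R\cup O$ is given by $(w,\arg z)$.

Take four copies of $X$ indexed by $(\Z/2)^2$. Glue those differing in the first index along the odd faces, and those differing in the second index along the even faces. The flat conformal structure continues across each face by inversion. It also extends over the edges, since inversions in orthogonal spheres commute and four right-angled wedges fill a neighborhood of the edge. We obtain a flat conformal structure on $\widehat\Sigma\times S^1$, where $\widehat\Sigma$ is a closed oriented surface. It contains $R\cup O$, and its monodromy along $S^1$ is trivial.

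\smallskip
\textit{Deforming.} Let $\Sigma\times S^1$ be the complement of $\intr R$, and keep only $(\Sigma\times S^1)\cup\mathcal C$. Since $\pi_1(\Sigma)$ is free, all representations of it near the present one are realized by a smooth family of flat connections, with trivial monodromy along $S^1$.

On $\mathcal C\cup O$ such a connection has the same monodromy as $d+a\eta$ for a small $a$, where $\eta=0$ on $O$. So it equals $d+a\eta$ there after a gauge transformation close to the identity. The original section remains immersive for all nearby connections, and this gives $\mathcal U$.
\end{proof}

We write $Q_k=\Sigma\times[0,k]$ for $k$ full turns in the infinite cyclic cover of $\Sigma\times S^1$, with its corners rounded. This is a handlebody whose monodromy does not depend on $k$. We call $\partial\Sigma\times[0,k]$ its \textit{side}. Each turn contains a copy of $O$, adjacent to a copy of $D$ in the side.

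\subsection{Step 3: extending over the complement}

Let $\rho:\pi_1(M)\to G$ have dense image. Fix a lift to $\mathrm{Spin}(4,1)$ and a spin structure on $M$. In this step the system of bumps is arbitrary, and \textit{uniform constants are independent of it}. In particular, they do not depend on $\Sigma$ or $a$.

\begin{prop}\label{prop3}
There are a collar $A$ and a family $\mathcal K$ as in Proposition \ref{prop1} such that the following holds for every system of bumps. For some element of $\mathcal U$ and some $k$, there is an embedding $Q_k\subset M$ under which the developing map of $Q_k$ is a section of the flat bundle of $\rho$. This section extends immersively over the complement of the interiors of disjoint copies $P_j$ of $P$, attached to $Q_k$ along copies of $D$. On the collar of each $P_j$ it continues as a member of $\mathcal K$.
\end{prop}

By density, we can send a free basis of $\pi_1(\Sigma)$ to elements of $\pi_1(M)$ whose images under $\rho$ define a point of $\mathcal U$. Represent these elements by an embedded wedge of circles, and identify $Q_5$ with its regular neighborhood. A full twist of a handle changes the induced spin structure on that handle and does not affect $\pi_1$. So we can make the developing section of $Q_5$ admissible.

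Let $W=M\setminus\intr Q_5$. Then $\pi_1(W)$ surjects onto $\pi_1(M)$, so its monodromy, still denoted by $\rho$, is dense. The section continues to an admissible section $F$ on a collar of $\partial W$. Over the turns $[1,4]$ we take this collar to be the corresponding part $N$ of the cyclic cover of $\mathcal C_a$. Choose $y_0\in\widetilde W$ over the disc $D$ of the middle turn, and conjugate $\rho$ so that $F=f_0$ near $y_0$.

\begin{lem}\label{domain}
The section $F$ is part of bounded data on $W$ with uniform constants, whose charts near the middle turn are the fixed charts of $\mathcal C$. Moreover, there is a connected, relatively compact set $V\subset\widetilde W$ containing $y_0$ such that:
\begin{itemize}
\item[(a)] $V$ projects onto $W$, and each unit ball meets a uniformly bounded number of translates of $V$;
\item[(b)] $s(V)$ lies within a uniform distance of $o$.
\end{itemize}
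\end{lem}

\begin{proof}
\textit{The collar.} Choose a smooth metric on $W$ that is the fixed metric of $\mathcal C$ on $N$, and for which $F$ has uniformly bounded conformal distortion. This is possible because away from $N$ we may make $F$ conformal. Divide lengths by
\[
r=\max\big(\delta,\ \min(1,\operatorname{dist}(\cdot,W\setminus N))\big),
\]
where $\delta$ is small enough, depending on all previous choices. Where $r>\delta$ we are magnifying the model $\mathcal C_a$, which varies in a compact family. Where $r=\delta$, the transition maps and $F$ are as close to affine as we like.

Hence (B1) holds with uniform constants, and for each $y$ over the collar some $g_y\in G$ makes $g_y\circ F$ uniform near $y$. Two such elements differ by a uniformly bounded amount, since a M\"obius map is controlled by its $2$-jet at a point. After scaling by a uniform constant, all this holds on a uniformly bi-Lipschitz collar $\partial W\times[0,5]$. Taking centers of mass with a partition of unity, we get a continuous equivariant map $s_0$ on the lifted collar, uniformly close to $y\mapsto g_y^{-1}o$.

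\smallskip
\textit{A covering.} By density, there is a set $S\subset\pi_1(W)$ of uniformly bounded size such that $\rho(S)o$ lies in the ball of radius $3$ about $o$, and is $1$-dense in the ball of radius $2$. Prolong the collar segment at $y_0$ to a point $x_0$ just beyond the collar. Represent $S$ by an embedded wedge of loops based at the image of $x_0$ and missing the collar.

Extend $s_0$ over the prolonged segment and the lifted loops by geodesics, with $s_0(x_0)=o$. Then extend it continuously and equivariantly to $\widetilde W$, using the contractibility of $\HH^4$. Let $X_0$ be a small open regular neighborhood of the union of the segment and the lifted loops issuing from $x_0$. Then $s_0(X_0)$ is uniformly close to $o$.

Choose connected open sets $U_1,\ldots,U_m\subset\widetilde W$ with piecewise smooth boundaries, whose projections cover $W$, and on which $s_0$ has uniformly bounded oscillation. In the collar, use products of $[0,5)$ with discs of uniform size. Elsewhere, use neighborhoods of the cells dual to a fine triangulation, outside the collar of width $4$. The translates of the closures of these sets and of $X_0$ have uniformly bounded multiplicity, although $m$ is not uniformly bounded.

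\smallskip
\textit{Tubes.} For each $j$, choose a path $\alpha:[-1,0]\to\widetilde W$ from $U_j$ to $x_0$, outside the collar of width $3$. Put $c(u)=s_0(\alpha(-u))$, and choose $0=u_0<\cdots<u_n=1$ so that each $c([u_{i-1},u_i])$ has diameter at most $1$. Starting from $\gamma_1=1$, choose inductively
\[
\gamma_{i+1}\in\gamma_iS\quad\text{with}\quad d\big(\rho(\gamma_{i+1})o,\ c(u_i)\big)\leq1 .
\]
Extend $\alpha$ over $[u_{i-1},u_i]$ by the lifted loop from $\gamma_ix_0$ to $\gamma_{i+1}x_0$, which lies in $\gamma_iX_0$. Then
\begin{equation}\label{track}
s_0(\alpha(t))\text{ is uniformly close to }\rho(\gamma_i)o\quad\text{whenever } u_{i-1}\leq|t|\leq u_i .
\end{equation}

Perturb these $m$ paths so that they project to disjoint embedded arcs, in general position with respect to the boundaries of our open sets. Thicken them to very thin tubes $\{(z,t):|z|\leq1,\ |t|\leq1\}$. Removing all translates of the open tubes from $X_0$ and $U_j$ leaves connected sets $X_0^\circ$ and $U_j^\circ$. Divide the $j$-th tube into the layers
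\[
L_i=\{(z,t):u_{i-1}\leq\max(|t|,1-|z|)\leq u_i\}.
\]
Each layer is connected. It meets the lateral boundary $\{|z|=1\}$ where $u_{i-1}\leq|t|\leq u_i$, and so it meets $\gamma_iX_0^\circ$. The last layer $L_n$ contains both end discs, so it also meets $U_j^\circ$.

Define $s$ equivariantly by $s=s_0$ outside the open tubes, and $s=\rho(\gamma_i)o$ on $L_i$ inside them, with either choice on common faces. Let $V$ be the union of $X_0^\circ$ and, for every $j$, the sets $\gamma_i^{-1}L_i$ and $\gamma_n^{-1}U_j^\circ$. It is connected and projects onto $W$. By \eqref{track}, it satisfies (b), and the jumps of $s$ are uniformly bounded.

Thus every point has a neighborhood on which $s$ has uniformly bounded oscillation, and which meets a uniformly bounded number of translates of $V$. In the collar of width $2$, these neighborhoods have uniform size. Divide lengths once more, by a function that is $1$ on $\partial W\times[0,1]$, is $\max(\delta',2-t)$ on $\partial W\times\{t\}$ for $1\leq t\leq2$, and is $\delta'$ elsewhere. This preserves (B1) and (B3). By compactness, (B2) and (a) hold once $\delta'$ is small enough.
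\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
Take a maximal $1$-separated subset of $W$, and consider those of its lifts that lie within distance $1$ of $V$. Join two of them if their distance is at most $3$. This finite graph is connected and has uniformly bounded valence. By (a), each point of the subset has at least one, and boundedly many, lifts in it.

Walk around a spanning tree of the graph, starting from $y_0$. The projected path passes uniformly close to every point of $W$, and has uniformly bounded length in each unit ball. Push it off the boundary after an initial segment, and apply Lemma \ref{arcs}. We obtain an arc $\tau$ with the same properties and a uniformly embedded tubular neighborhood. By (b), the function $s$ stays uniformly close to $o$ along the lift of $\tau$ at $y_0$.

Attach a solid cylinder to $W$ along the side, so that near the middle turn $W$ is the complement of a tube about an arc $J$. Prolong $\tau$ to $J$. Push $J$ across a ribbon of small uniform width along $\tau$, obtaining an arc $J'$ that runs along $\tau$ and back. This isotopy is supported in a topological ball $\mathcal B$, a uniform neighborhood of $\tau$ and of a short piece of $J$. Inside $\mathcal B$, the arc $J$ and an arc of $\partial\mathcal B$ bound a disc on the side opposite to $\tau$. Adding the ribbon gives such a disc $\Delta$ for $J'$.

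The isotopy identifies $W$ with the complement $W'$ of a tube about $J'$. We take this tube to have a small uniform radius along $\tau$. Parametrize a collar of the new side by turns of $\mathcal C$, each of about unit length along $\tau$, so that $\Delta$ lies at a constant value of $\arg w$. Let $k$ be the total number of turns. Putting the structure $\mathcal C_a$ on this collar amounts to replacing $Q_5\subset M$ by $Q_k$. The resulting section is still admissible, because $Q_k$ retracts onto $\Sigma$.

Over $W'\cap\mathcal B$, the flat bundle is trivialized off $\Delta$ by continuation from $y_0$. The transition across $\Delta$ is $\exp(\pm a)$, which is uniformly bounded. Redefine $s$ to be $o$ in this trivialization. The old values were uniformly close to $o$ along $\tau$, so (B2) still holds. Since $\Delta$ lies at constant $\arg w$, this trivialization differs from the model one by a bounded amount on every turn. Hence (B3) holds as well, after narrowing the collar by a uniform factor.

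So $W'$ carries bounded data with uniform constants. The copies $P_j$ of $P$ in the turns along $\tau$ are uniformly embedded, and pass uniformly close to every point. Lemma \ref{global} now gives a uniform section outside the balls $P_j'$, which is unchanged on a uniform collar of the boundary. Take $A\subset P\setminus P'$. The restrictions of this section to the copies of $A$ satisfy uniform bounds, and equal $f_0$ on a uniform neighborhood of $D$. Let $\mathcal K$ be the family of \textit{all} immersions of $A$ with these two properties. It does not depend on the system of bumps.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm3}]
Reduce the structure group of the flat bundle to $\mathrm{SO}(4)$. An immersive section identifies the associated rank four vector bundle with $TM\oplus\R$. Its class $w_2$ then vanishes, since $M$ is parallelizable. This class is the obstruction to lifting $\rho$, so the condition is necessary.

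Conversely, let $\rho$ be dense and liftable. First take the family $\mathcal K$ of Proposition \ref{prop3}. Next take the system of bumps that Proposition \ref{prop1} associates with $\mathcal K$. Finally, apply Propositions \ref{prop2} and \ref{prop3} to this system. We get an immersive section over $M\setminus\bigcup\intr P_j$, in which each hole $P_j$ is adjacent to its own copy of $O$ inside $Q_k$.

The union of $P_j$ with this copy is a ball, over which the flat bundle is trivial. Discard the section on the copy of $O$, and fill the whole ball by Proposition \ref{prop1}. The boundary values agree, so by \S\ref{fcs} we obtain a flat conformal structure on $M$ with monodromy $\rho$.
\end{proof}

To apply this theorem we need dense subgroups.

\begin{lem}\label{dense}
For every $x\neq1$ in $G$ there is $y\in G$ such that $\langle x,y\rangle$ is dense.
\end{lem}

\begin{proof}
Choose $p\in\HH^4$ with $xp\neq p$, and two orthogonally complementary hyperbolic planes $\Pi_1,\Pi_2$ through $p$, neither containing $xp$. Let $y$ generate a dense subgroup of the torus $T$ of rotations of $\Pi_1$ and $\Pi_2$ about $p$. Let $H$ be the closure of $\langle x,y\rangle$.

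The Lie algebra of $G$ is $\mathfrak t\oplus W_+\oplus W_-\oplus V_1\oplus V_2$. Here $\mathfrak t\oplus W_+\oplus W_-$ is the algebra of the stabilizer of $p$, and $V_i$ consists of the infinitesimal translations along $\Pi_i$ at $p$. The last four summands are pairwise non-isomorphic irreducible $T$-modules. So the Lie algebra $\mathfrak h$ of $H$ is the sum of $\mathfrak t$ and some of them. We have
\[
[W_\pm,V_1]=V_2,\qquad [W_\pm,V_2]=V_1,\qquad [V_1,V_2]=W_+\oplus W_- .
\]
Thus, if $H\neq G$, either $\mathfrak h$ lies in the stabilizer of $p$, or $\mathfrak h=\mathfrak t\oplus V_i$. In the first case $p$ is the only fixed point of the identity component of $H$. In the second, $\Pi_i$ is its only invariant plane. Since $x$ normalizes this component, it preserves $p$ or $\Pi_i$, contrary to our choices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{dense}, the free group of rank two has a dense representation into $G$, and this lifts because the group is free. So by Theorem \ref{thm3}, $M$ is conformally flat whenever $\pi_1(M)$ surjects onto this group. This holds for $M(g,e)$ with $g\geq2$, through the fundamental group of the base.

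The manifolds $M(0,e)$ are spherical or $S^1\times S^2$, and $M(1,0)$ is the flat torus. All of these are conformally flat. The manifolds $M(1,e)$ with $e\neq0$ are not, by \cite{Go1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume $M\neq S^3$. Then $\pi_1(M)$ has a representation into $\mathrm{Spin}(4,1)$ with non-central image. Indeed, if $H_1(M;\Z)\neq0$, embed a non-trivial finite cyclic quotient in one factor of $\mathrm{Spin}(4)=\mathrm{SU}(2)\times\mathrm{SU}(2)$. Otherwise $M$ is an integral homology sphere other than $S^3$, and by Zentner \cite{Ze} its group has an irreducible representation into $\mathrm{SL}_2(\C)=\mathrm{Spin}(3,1)$.

Let $x\neq1$ lie in the image of the induced representation into $G$, and choose $y$ by Lemma \ref{dense}. Extend the representation to $\pi_1(M\#(S^1\times S^2))=\pi_1(M)*\Z$ by sending the new generator to a lift of $y$. Its projection to $G$ is dense and liftable, so Theorem \ref{thm3} applies.
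\end{proof}

\end{document}
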